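\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}

\begin{document}

\title[The Eyring--Kramers formula for the Potts model]
{Metastability of non-reversible dynamics of the two-dimensional Potts model at fixed temperature, the Eyring--Kramers formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $q$-state Potts model on a square of side $L$ with free boundary, at a fixed low temperature, under finite-range dynamics, reversible or not, whose local updates preserve the Gibbs measure. On the time scale $L^2e^{\tau L}$, where $\tau$ is the surface tension, the phase evolves as a Markov chain. We obtain the mean transition time, the capacities, the low spectrum and the mixing time up to a factor $1+o(1)$.
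\end{abstract}

\maketitle

\section{Introduction}

The Eyring--Kramers formula gives the mean transition time between metastable states up to a factor $1+o(1)$. For reversible chains in a finite-dimensional potential it goes back to \cite{BEGK}; see also \cite{BH}. Landim and Seo \cite{LS} extended it to non-reversible random walks whose generator is a sum of cycle generators, with the cyclic dynamics of the mean-field Potts model in view. Non-reversible diffusions were treated in \cite{LMS,LeS} and, without an explicit invariant measure, in \cite{Nec}. In these works the transition is decided near finitely many saddle points.

Much less is known for the systems that mean-field models imitate, in which the interaction has short range, the temperature is fixed and the volume diverges. For the two-dimensional Ising and Potts models without external field, Nardi and Zocca \cite{NZ} found the energy barrier, and Kim and Seo proved the Eyring--Kramers formula, for a cyclic dynamics as well \cite{KS1} and in growing volumes \cite{KS2}. These results require the temperature to vanish. At fixed temperature, Martinelli \cite{Mar} and Cesi, Guadagni, Martinelli and Schonmann \cite{CGMS} showed that the Ising Glauber dynamics on a square with free boundary has spectral gap $e^{-(\tau+o(1))L}$. Relaxation within one Ising phase was recently shown to be polynomial \cite{GG}. The Potts dynamics with $q\ge3$ is not monotone, and for it we know only of bounds $e^{cL}$ and $e^{CL}$ on the relaxation time; see \cite{GL}.

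We prove the Eyring--Kramers formula in this regime, for every $q\ge2$, every sufficiently low temperature, and the natural analogue of the class of dynamics in \cite{LS}. There is no saddle point. A transition occurs when a rough interface, joining two opposite sides of the square, diffuses across a plateau of the free energy. This produces the prefactor $L^2$. The unstable eigenvalue in the formula of \cite{LS} is replaced by the mobility of the interface, a transport coefficient introduced for reversible dynamics by Spohn \cite{Spo}.

There are three difficulties. The mobility must be shown to be positive, although the interface carries arbitrarily large defects. The dynamics must be homogenized, although no diffusive bound on the relaxation time of the interface is available. Finally, the creation of the interface at the boundary must be shown not to affect the rate. We use neither correlation inequalities nor integrability.

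\section{Notation and Results}
\label{s2}

\smallskip\noindent{\bf The Gibbs measure.} Fix $q\ge2$, and let $S=\bb Z/q\bb Z$ and $\Lambda=\{1,\dots,L\}^2$. A nearest-neighbor bond $xy$ of $\Lambda$ is \emph{broken} in $\sigma\in S^\Lambda$ if $\sigma_x\ne\sigma_y$. Let $H(\sigma)$ be the number of broken bonds, and $\mu$ the probability measure proportional to $e^{-\beta H}$. Throughout, $\beta\ge\beta_0(q)$ is fixed, with $\beta_0(q)$ sufficiently large, and $L\to\infty$. Write $Q_n(x)=\{y\in\Lambda:|y-x|_\infty\le n\}$.

\smallskip\noindent{\bf The dynamics.} The chain $\sigma(t)$ has generator $\mc L=\sum_{x\in\Lambda}\mc L_x$, where the Markov generators $\mc L_x$ satisfy the following conditions for some fixed $R$.
\begin{enumerate}
\item[(D1)] $\mc L_x$ reads and modifies only the spins in $Q_R(x)$. Its non-zero rates are bounded above and below, uniformly in $x$ and $L$.
\item[(D2)] The measure $\mu$ is stationary for each $\mc L_x$.
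\item[(D3)] Any change of the spin at $x$ alone can be achieved by a sequence of jumps of $\mc L_x$.
\item[(D4)] If $x$ is at distance more than $R+1$ from $\bb Z^2\setminus\Lambda$, then $\mc L_x$ is the translate of a rule $\mc L_0$ which does not depend on $L$.
\end{enumerate}
Condition (D2) means that $\mc L_x$ is a sum of cycle generators. The heat-bath and Metropolis dynamics are examples. Another is the cyclic dynamics, in which $\sigma_x$ jumps only to $\sigma_x+1$, at rate $\exp\{-\beta[\overline H_x(\sigma)-H(\sigma)]\}$, where $\overline H_x$ is the average of $H$ over the $q$ values of $\sigma_x$. It is not reversible for $q\ge3$.

\smallskip\noindent{\bf The valleys.} A \emph{contour} is a connected component of the set of edges dual to broken bonds. It is \emph{small} if it has fewer than $L/100$ edges, and \emph{large} otherwise. The valley $\mc E^a$, $a\in S$, consists of the configurations without large contours in which more than half of the sites have color $a$. By the Peierls estimate, $\mu(\mc E^a)\to1/q$. Let $\mu^a=\mu(\,\cdot\,|\mc E^a)$, and $\mc E(I)=\bigcup_{a\in I}\mc E^a$ for $I\subset S$.

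\smallskip\noindent{\bf Surface tension and mobility.} A \emph{type} of interface is an ordered pair $(a,b)$ of distinct colors together with a direction. We always describe a horizontal type, with $a$ below and $b$ above. Vertical types are obtained by exchanging the coordinates.

The Gibbs weight of an interface of a given type, per unit of height, is asymptotic to $(\omega/q)e^{-\tau L}$. The surface tension $\tau$ and the constant $\omega>0$ depend only on $\beta$ and $q$, and are defined in \eqref{w}. In Section \ref{s4} we also construct an infinite, translation invariant measure $\nu$ on $S^{\bb Z^2}$, under which there is exactly one infinite contour $\Gamma$, of the given type. Let $h(i)$ be the largest $y$ such that $\Gamma$ crosses the bond between $(i,y)$ and $(i,y+1)$. The normalization is $\nu(h(0)=k)=1$ for all $k$.

A \emph{test function} is a finite sum $G=\sum_kg_k\mb 1\{h(0)=k\}$, where each $g_k$ depends on finitely many spins. Let $\mathsf S_G$ be the formal sum of all translates of $G$, let $\mc X$ be the space of these sums, and let $A=\sum_ih(i)$ be the formal area below $\Gamma$. Increments of these sums under local changes of the spins are well defined.

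Denote by $\nabla_xf$ the vector of the $q-1$ increments of $f$ when the spin at $x$ is changed, and by $\pi_x$ the map which sets to $0$ all spins within distance $R$ of $x$. Put
\[
\mf b_x(f,g)=-(\mc L_xf)\,(g-g\circ\pi_x),\qquad
\bb B(\zeta,\zeta')=\int\mf b_0(\zeta,\zeta')\,d\nu .
\]
Let $\mc H$ be the Hilbert space generated by $\bb RA+\mc X$ with the seminorm $\|\zeta\|^2=\int|\nabla_0\zeta|^2d\nu$. We show in Section \ref{s4} that $\bb B$ is bounded and coercive on $\mc H$. By the Lax--Milgram lemma there is a unique $\eta\in A+\overline{\mc X}$ such that $\bb B(\eta,\zeta)=0$ for all $\zeta\in\mc X$. The \emph{mobility} of the type is
\begin{equation}\label{mob}
\mf m=\bb B(\eta,\eta)=\bb B(\eta,A).
\end{equation}
If each $\mc L_x$ is reversible, then $\mf m=\inf_G\bb B(A+\mathsf S_G,A+\mathsf S_G)$.

\begin{theorem}\label{t1}
For every type, $0<\mf m<\infty$.
\end{theorem}

Four types separate two given colors $a\ne b$. Let $r(a,b)$ be $\omega$ times the sum of their mobilities. Let $Y(t)$ be the Markov chain on $S$ with these symmetric rates, let $\mc L_Y$ be its generator, and set
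\[
\theta_L=L^2e^{\tau L}.
\]

\smallskip\noindent{\bf Hitting times and capacities.} Write $T_{\mc A}$ for the hitting time of $\mc A$. For disjoint sets, $\mathrm{cap}(\mc A,\mc A')=\mu[V(-\mc LV)]$, where $V(\sigma)=\bb P_\sigma[T_{\mc A}<T_{\mc A'}]$. The capacity $\mathrm{cap}_Y$ is defined in the same way from $Y$ and the uniform probability on $S$.

\begin{theorem}\label{t2}
For disjoint non-empty sets $I,I'\subset S$,
\[
\lim_{L\to\infty}\theta_L\,\mathrm{cap}(\mc E(I),\mc E(I'))=\mathrm{cap}_Y(I,I').
\]
\end{theorem}

\smallskip\noindent{\bf Metastability.} Let $\Psi$ be equal to $a$ on $\mc E^a$, and to an extra symbol outside the valleys. The mixing time of a chain is the first time at which its law, from every starting point, is within $1/4$ of equilibrium in total variation.

\begin{theorem}\label{t3}
\begin{enumerate}
\item[(a)] Starting from $\mu^a$, the finite-dimensional distributions of $\Psi(\sigma(t\theta_L))$ converge to those of $Y(t)$ started from $a$.
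\item[(b)] Counted with multiplicity, $q$ eigenvalues of $-\theta_L\mc L$ converge to the eigenvalues of $-\mc L_Y$. The real parts of all the others tend to $+\infty$.
\item[(c)] The mixing time of $\sigma(t)$, divided by $\theta_L$, converges to that of $Y(t)$.
\end{enumerate}
\end{theorem}

\smallskip\noindent{\bf Eyring--Kramers formula.}

\begin{theorem}\label{t4}
Let $T=T_{\mc E(S\setminus\{a\})}$. Then
\[
\bb E_{\mu^a}[T]=[1+o(1)]\,\frac{L^2\,e^{\tau L}}{\sum_{b\ne a}r(a,b)},
\]
and under $\bb P_{\mu^a}$ the ratio $T/\bb E_{\mu^a}[T]$ converges to a mean one exponential variable.
\end{theorem}

For the heat-bath dynamics all types have the same mobility, and the theorems give
\[
\bb E_{\mu^a}[T]\sim\frac{L^2e^{\tau L}}{4(q-1)\,\omega\,\mf m},\qquad
\mathrm{gap}\sim4q\,\omega\,\mf m\,L^{-2}e^{-\tau L}.
\]

\smallskip\noindent{\bf Remarks.}

\begin{remark}[Reversibility]
By \eqref{mob}, $\mf m$ is at least the mobility of the symmetrized dynamics. As in \cite{LS}, non-reversibility changes the transition time only by a constant factor, and the limiting chain is reversible.
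\end{remark}

\begin{remark}[Scope]
The free boundary is used in Section \ref{s7}, and we do not treat the torus. Nor do we treat temperatures close to the critical one, or dynamics for which $\mu$ is stationary but which admit no decomposition satisfying {\rm(D2)}.
\end{remark}

\section{Sector condition and contours}
\label{s3}

Constants $c,C>0$ depend only on $q$. Constants $C_\beta$ may also depend on $\beta$, on the dynamics, and on the test function under consideration. Set
\[
\ell=L^{9/10},\qquad W=\lceil\beta^{-1/2}\log L\rceil .
\]
A quantity is \emph{negligible} if it is $O(L^{-c\sqrt\beta})$. For large $\beta$ it remains so after multiplication by the fixed powers of $L$ which appear below. Note that $e^{-c\beta W}$ is negligible, while $e^{CW}\le L^{1/10}$.

\smallskip\noindent{\bf Dirichlet form and sector condition.} Let
\[
\mc D_U(f)=\sum_{x\in U}\mu[|\nabla_xf|^2],\qquad \mc D=\mc D_\Lambda,\qquad \mc B(f,g)=\mu[(-\mc Lf)g].
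\]
The function $g\circ\pi_x$ is unchanged by the jumps of $\mc L_x$, so (D2) gives $\mc B(f,g)=\sum_x\mu[\mf b_x(f,g)]$. Condition on the spins outside $Q_R(x)$. There remain boundedly many configurations, with comparable weights. Hence (D1)--(D3) give
\begin{equation}\label{sector}
\mu[|\mf b_x(f,g)|]^2\le C_\beta\,\mc D_{Q_R(x)}(f)\,\mc D_{Q_R(x)}(g),\qquad
\mu[|\nabla_xf|^2]\le C_\beta\,\mu[\mf b_x(f,f)].
\end{equation}
In particular $\mc B(f,f)$ is comparable to $\mc D(f)$, and $\mc B(f,g)^2\le C_\beta\mc D(f)\mc D(g)$.

\smallskip\noindent{\bf The gas of contours.} Label each edge of a contour $\gamma$ by the difference of the two spins it separates. The labels add up to zero around each plaquette, so $\gamma$ alone defines a configuration $\sigma^\gamma$, up to an additive constant. Thus configurations modulo constants correspond to families of vertex-disjoint labeled contours, each of weight $e^{-\beta|\gamma|}$. At most $C^n$ labeled contours with $n$ edges pass through a given vertex.

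A small contour \emph{covers} the sites inside the smallest rectangle containing it. We normalize $\sigma^\gamma$ to vanish at all other sites.

Given contours $\gamma_1,\dots,\gamma_k$ are all present with probability at most $\prod_ie^{-\beta|\gamma_i|}$. For small contours this also holds conditionally on the large ones. Therefore, for $\phi\ge0$,
\begin{equation}\label{peierls}
E\exp\sum_{\gamma\text{ present}}\phi(\gamma)\le\exp\sum_\gamma e^{-\beta|\gamma|}(e^{\phi(\gamma)}-1).
\end{equation}
We need three consequences for the small contours.
\begin{enumerate}
\item[(P1)] Those which cover at least one of $n$ given sites have total length at least $m$ with probability at most $\exp\{-\beta m/2+ne^{-c\beta}\}$.
\item[(P2)] They cover more than $L^2/100$ sites with probability at most $e^{-(2\beta-1)L}$.
\item[(P3)] For any coupling of two such gases, the probability that a given site is joined to distance $n$ by a path of sites, each covered in one of the two gases, is at most $Ce^{-c\beta n}$. Diagonal steps are allowed.
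\end{enumerate}
For (P1) take $\phi=\beta|\gamma|/2$ on the contours concerned, and for (P2) take $\phi=50\beta|\gamma|^2/L$. In (P3) there is a chain of distinct contours with touching rectangles and total length $m\ge n$. There are at most $C^m$ such chains, and one of the gases supplies half of the length.

\smallskip\noindent{\bf Coupling.} We use the exchange argument of van den Berg \cite{vdB}. Suppose that two gases have the same allowed contours and weights, except for contours meeting a set $K$. Sample them independently, and mark the contours linked to $K$ by a chain of intersecting contours of the two samples. Exchanging all unmarked contours preserves the joint law. The first sample before the exchange and the second one after it therefore form a coupling in which the unmarked contours agree. By (P3), the marked ones stay within distance $n$ of $K$, except with probability $C|K|e^{-c\beta n}$.

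\smallskip\noindent{\bf Comments on the proof.} We consider a bounded, almost harmonic function $f$ with $\mc D(f)=O(1/\theta_L)$, and compute $\mc B(f,F^a)$, where $F^a$ is a smoothed indicator of the phase $a$. As in the resolvent approach of \cite{LMaS}, all the theorems follow from this computation.

Two observations make it possible. First, the Poincar\'e constant of a box of side $N$ with a typical boundary condition is $e^{CN}$, with $C$ independent of $\beta$, while a defect of size $N$ has probability $e^{-c\beta N}$. Defects can therefore be moved at a finite mean cost. Second, the ends of the interface are free. After averaging over a boundary layer of logarithmic width, $f$ itself yields a test function for $\nu$. This replaces the characterization of closed forms in Varadhan's non-gradient method \cite{Var}, from which we borrow the idea of summing the translates of a conditional expectation.

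\smallskip\noindent{\bf Summary of the article.} Section \ref{s4} describes the interface at equilibrium, and Section \ref{s5} contains the Poincar\'e inequalities. In Section \ref{s6} we prove Theorem \ref{t1} and determine $f$ near the edges of the plateau. The main computation is in Section \ref{s7}, and the remaining theorems are deduced in Sections \ref{s8}--\ref{s10}. The appendix contains a random walk estimate.

\section{The interface at equilibrium}
\label{s4}

\subsection{Walls}
This representation is classical \cite{Gal,DKS}. Fix a type. An \emph{interface} is a contour $\Gamma$ of the strip $\{1,\dots,L\}\times\bb Z$ such that $\sigma^\Gamma$ can be taken equal to $a$ far below and to $b$ far above. If $\Gamma$ lies between the rows $1$ and $L$, let $[\Gamma]$ be the set of configurations obtained from $\sigma^\Gamma$ by adding small contours disjoint from $\Gamma$.

The cluster expansion \cite{KP} writes the logarithm of the partition function of the small contours as a sum of terms $\varphi_\Lambda(\mc C)$ over connected sets $\mc C$ of dual edges. Here $\varphi_\Lambda(\mc C)$ depends only on the allowed contours contained in $\mc C$, and $|\varphi_\Lambda(\mc C)|\le e^{-\beta|\mc C|/2}$. Hence
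\[
\mu([\Gamma])=\frac{1+O(e^{-cL})}q\exp\Big\{-\beta|\Gamma|-\sum_{\mc C\text{ touching }\Gamma}\varphi_\Lambda(\mc C)\Big\}.
\]
Let $\mb w(\Gamma)$ be this expression without the error term, and with $\varphi_\Lambda$ replaced by the coefficient $\varphi$ which ignores the top and bottom sides and the restriction on the length. We set $\varphi(\mc C)=0$ if $\mc C$ leaves the strip or touches both of its sides. If $d(v)$ is the distance from $v$ to the top and bottom sides,
\begin{equation}\label{ideal}
\Big|\log\frac{\mu([\Gamma])}{\mb w(\Gamma)}\Big|\le e^{-cL}+\sum_{v\in\Gamma}e^{-c\beta d(v)} .
\end{equation}

Let $n(\mc C)$ be the number of edges of $\Gamma$ touching $\mc C$. Summing over all connected sets of the plane, $\sum_{\mc C}n(\mc C)e^{-\beta|\mc C|/2}=\kappa|\Gamma|$ for a constant $\kappa\le e^{-c\beta}$. For $\mc C$ touching $\Gamma$ let $\varphi'(\mc C)=n(\mc C)e^{-\beta|\mc C|/2}-\varphi(\mc C)\ge0$. Expanding $\prod_{\mc C}[1+(e^{\varphi'(\mc C)}-1)]$ writes $\mb w(\Gamma)$ as a sum of non-negative weights of interfaces \emph{decorated} by families of sets $\mc C$.

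A column is a \emph{cut column} if it meets exactly one edge of $\Gamma$ and no decoration. Cut columns divide the decorated interface into \emph{pieces}. The \emph{size} $|\xi|$ of a piece counts its vertical edges, its horizontal edges in excess of one per column, and the edges of its decorations. A piece of positive size is a \emph{wall}. It occupies an interval of at most $|\xi|+1$ of the positions $\frac12,\frac32,\dots,L+\frac12$. The other positions are \emph{free}.

Modulo vertical translations, a decorated interface is an arbitrary family of walls occupying disjoint intervals. Its weight is $q^{-1}e^{-(\beta+\kappa)L}\prod_\xi z(\xi)$, and the walls of size $n$ occupying a given position have total activity $\sum z(\xi)\le(Ce^{-\beta/2})^n$. The activities are translation invariant, except for walls occupying an extreme position. The cluster expansion for this one-dimensional gas gives
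\begin{equation}\label{w}
w:=\sum_{\Gamma\text{ modulo vertical translations}}\mb w(\Gamma)=[1+O(e^{-cL})]\,\frac\omega q\,e^{-\tau L},\qquad|\tau-\beta|\le1 .
\end{equation}
By symmetry, $\omega$ and $\tau$ do not depend on the type. Note that $1/\theta_L$ is of order $w/L^2$.

We call a decorated interface modulo vertical translations a \emph{shape}, and denote its law by $\mb Q$. Let $t(i,j)$ be the total size of the walls occupying at least one position in $[i-\frac12,j+\frac12]$. It bounds the vertical extent of $\Gamma$ over this interval, and the number of columns there which are not cut columns. As in \eqref{peierls},
\begin{equation}\label{walls}
\mb Q\big[e^{\beta t(i,j)/4}\big]\le\exp\{e^{-c\beta}(j-i+2)\}.
\end{equation}
The coupling of Section \ref{s3} applies to the gas of walls.

After an exponential tilt by their widths, the weights of the pieces sum to one. Thus $\mb Q$ is also the law of independent pieces, identically distributed except for the two extreme ones, conditioned on their total width. This conditioning has probability bounded below. The sizes have exponential tails, and the height increments of the inner pieces are symmetric and non-degenerate. Consequently, outside an event of negligible probability, $\Gamma$ has vertical extent at most $L^{2/3}/2$, $t(1,L)\le L/10^4$, and every wall has size at most $L^{1/20}$.

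To define $\nu$, sample the gas of walls on the whole line, distribute $h(0)$ according to the counting measure, and add the gas of finite contours of the plane disjoint from $\Gamma$. This measure is translation invariant.

\subsection{Channels}
Let $\bar h=L^{-1}\sum_{i=1}^Lh(i)$. The \emph{channel} $\mc W$ of the type is the union of the sets $[\Gamma]$ over the interfaces with vertical extent at most $L^{2/3}$ and $\ell\le\bar h\le L-\ell$. Different channels are disjoint. A set of configurations is called negligible if its measure under $\mu/w$, or under $\nu$, is negligible.

Let $i_0=\lfloor L/2\rfloor$, and let $\Lambda'$ be the set of sites at distance more than $2W$ from $\bb Z^2\setminus\Lambda$.

\begin{lemma}\label{tv}
Uniformly in $k\in[5\ell/4,L-5\ell/4]$, the images on $S^{\Lambda'}$ of the measures
\[
w^{-1}\mu(\,\cdot\,;\mc W,\,h(i_0)=k)\qquad\text{and}\qquad\nu(\,\cdot\,;h(i_0)=k)
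\]
are at negligible total variation distance.
\end{lemma}

\begin{proof}
By \eqref{ideal}, we may take the shape to have law $\mb Q$. Couple the two gases of walls so that they agree at distance more than $W$ from the ends. The interfaces then agree there, since they agree at $i_0$. Now couple the two gases of contours, with $K$ a neighborhood of width $W$ of the boundary of $\Lambda$.
\end{proof}

On $[\Gamma]$ we regard $\zeta\in\bb RA+\mc X$ as a function, by keeping the terms which involve only columns and spins of $\Lambda$. On the other configurations we set $\zeta=0$. Note that $|\mathsf S_G|\le C_\beta L$.

\begin{lemma}\label{loc}
Let $\zeta\in\bb RA+\mc X$. Outside a negligible subset of $\mc W$, the following hold.
\begin{enumerate}
\item[(a)] Any modification inside a square of radius $L^{1/10}$ gives a configuration in some $[\Gamma']$, where $\Gamma'$ has vertical extent at most $L^{2/3}$. It changes $\bar h$ by at most $1$.
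\item[(b)] $\nabla_x\zeta=0$ unless $\Gamma$ passes within distance $C_\beta$ of $x$.
\item[(c)] If $x\in[2\ell,L-2\ell]^2$, then $\nabla_x\zeta$ is a function of the spins within distance $L^{1/10}$ of $x$. The same function represents $\nabla_x\zeta$ under $\nu$, outside a negligible subset of $\{0\le h(i_0)\le L\}$.
\end{enumerate}
Moreover, $\mu[|\nabla_x\zeta|^p;\mc W]\le C_\beta w$ and $\int|\nabla_0\zeta|^pd\nu<\infty$ for $p=2,4$.
\end{lemma}

\begin{proof}
A modification inside a square affects only the contours which touch the square. If $\Gamma$ is one of them, take the nearest cut columns enclosing the square and the small contours touching it. Beyond these columns the interface is unchanged. All walls and small contours have size at most $L^{1/20}$ outside a negligible set, and (a) and (b) follow. On the same set, $\Gamma$ is recognized near $x$ as the contour which leaves the square of radius $L^{1/10}$. This gives (c).

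When one spin is changed, $h$ changes in at most $Cn$ columns, and by at most $Cn$, where $n$ is one plus the total size of the contours and walls just described. By (P1) and \eqref{walls}, $n$ has exponential tails. So has the number of vertical translates of a shape which pass near $x$. The moment bounds follow.
\end{proof}

Letting $L\to\infty$ in these two lemmas shows that $\nu$ has the same local conditional distributions as $\mu$. The proof of \eqref{sector} then shows that $\bb B$ is bounded and coercive on $\mc H$. The lemmas also give, uniformly in $x\in[2\ell,L-2\ell]^2$,
\begin{equation}\label{loclim}
w^{-1}\mu[|\nabla_x\zeta|^2;\mc W]\to\|\zeta\|^2,\qquad
w^{-1}\mu[\mf b_x(\zeta,\zeta');\mc W]\to\bb B(\zeta,\zeta').
\end{equation}

\subsection{Smoothed indicators of the phases}
Let $\Theta$ be equal to $0$ on $(-\infty,4\ell]$, to $1$ on $[L-4\ell,\infty)$, and linear in between. On the channel of type $(a,b)$ let $F^a=\Theta(\bar h)$, $F^b=1-\Theta(\bar h)$, and $F^e=0$ for the other colors $e$. Outside the channels let $F^a=\mb 1\{\rho_a>1/2\}$, where $\rho_a$ is the density of color $a$. Then $F^a$ equals $1$ on $\mc E^a$ and $0$ on the other valleys.

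\begin{lemma}\label{F}
Outside a negligible set, a change of one spin which alters $F^a$ starts and ends in the same channel. In particular, $\mc D(F^a)\le C_\beta/\theta_L$.
\end{lemma}

\begin{proof}
By Lemma \ref{loc}(a), outside a negligible set a channel can be left only when $\bar h$ crosses $\ell$ or $L-\ell$. By (P2), this does not alter $F^a$. Changes entering a channel have comparable weights. It remains to show that the configurations outside the channels with $|\rho_a-\frac12|\le1/L$ form a negligible set.

By (P2) and the Peierls estimate, we may assume that small contours cover at most $L^2/100$ sites and that large contours have total length at most $1.05L$. Remove the small contours. The density of $a$ is now in $[0.48,0.52]$. Call a row or a column \emph{mixed} if it contains $a$ and another color. There are at most $1.05L$ mixed lines.

If there were an unmixed row and an unmixed column, then either all sites of color $a$, or all other sites, would lie on both a mixed row and a mixed column. This is impossible, since $0.525^2<0.48$. So we may assume that all columns are mixed.

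Then at most $0.05L$ rows are non-constant, so two constant rows have different colors. Some large contour $\Gamma$ takes different values on them. It does not cross them, and hence is an interface, of vertical extent at most $0.05L$. The other large contours have total length at most $0.05L$. The bound on the density now places $\Gamma$ between the heights $0.4L$ and $0.6L$, where \eqref{ideal} applies. Each further large contour costs a factor $e^{-cL}$, and a vertical extent above $L^{2/3}$ is negligible. This proves the first assertion. The second follows from Lemma \ref{loc}.
\end{proof}

\section{Poincar\'e inequalities}
\label{s5}

We replace a configuration, one site at a time, by an independent sample of a pure phase. Such paths are standard \cite{Mar}. The point is to keep track of the dependence on $\beta$.

A boundary condition $\xi$ for a set $U$ assigns colors to some of its outer neighbors and leaves the others free. Write $H_U(\cdot|\xi)$, $Z_U(\xi)$ and $\mu_U^\xi$ for the energy, the partition function and the Gibbs measure. The boundary condition $b$ assigns $b$ to all outer neighbors. Let $N_b(\xi)$ be the number of boundary bonds whose outer end is assigned a color other than $b$.

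\begin{lemma}\label{sweep}
Read a rectangle $B$ with sides at most $n$ row by row from the top, and let $U$ be an initial segment. Let $\xi$ be a boundary condition for $U$, and $\mc A$ an event determined by the top row of $U$. Suppose that $H_U(\cdot|\xi)\ge N_b(\xi)-k$ on $\mc A$, where $k\ge0$. Then the marginal $P$ of $\mu_B^b$ on $U$ satisfies
\[
\mu_U^\xi(\mc A)\,P\le e^{Cn+\beta(k+1)}\mu_U^\xi .
\]
\end{lemma}

\begin{proof}
We first claim that if $H_U(\cdot|\xi)\ge m$ on $\mc A$, with $m\le4n$, then
\begin{equation}\label{Z}
Z_U(\xi)\,\mu_U^\xi(\mc A)\le e^{Cn-\beta m}Z_U(b).
\end{equation}
Consider the contours which touch the dual circuit surrounding $U$. They alone define a configuration with the same top row, so their total length $j$ is at least $m$. There are at most $C^{n+j}$ such families. The remaining contours define a configuration compatible with the boundary condition $b$, so their total weight is at most $Z_U(b)$. Summing over $j$ proves \eqref{Z}.

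Let $U'=B\setminus U$ and $\chi\in S^U$. Let $N$ be the number of bonds from $U$ to $U'$ whose end in $U$ does not have color $b$. All but one of them are vertical, and each vertical one forces a broken bond in its column. So \eqref{Z}, whose proof applies to $U'$, gives $Z_{U'}(\chi,b)\le e^{Cn-\beta(N-1)}Z_{U'}(b)$. Also $Z_U(b)Z_{U'}(b)\le Z_B(b)$, because a broken bond has an end of color other than $b$. Hence
\[
P(\chi)=\frac{e^{-\beta H_U(\chi|b)+\beta N}Z_{U'}(\chi,b)}{Z_B(b)}\le e^{Cn+\beta}\,\frac{e^{-\beta H_U(\chi|b)}}{Z_U(b)} .
\]
To conclude, use $H_U(\chi|b)\ge H_U(\chi|\xi)-N_b(\xi)$, and \eqref{Z} with $m=N_b(\xi)-k$.
\end{proof}

\subsection{Equilibration inside a phase}
Partition $S^\Lambda$ into cells $\Omega_a$ according to the most frequent color in the top row, with any rule for ties. By (P1) and (P2), $\mu(\Omega_a\triangle\mc E^a)\to0$. Write $f^a=\mu[f|\Omega_a]$.

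\begin{proposition}\label{global}
For every $f$,
\[
\sum_{a\in S}\mu[(f-f^a)^2;\Omega_a]\le e^{-\beta L/(2q)}\,\theta_L\,\mc D(f).
\]
\end{proposition}

\begin{proof}
Take $\sigma$ from $\mu$ restricted to $\Omega_b$, and replace it, row by row from the top, by an independent sample $\chi$ of $\mu_\Lambda^b$. At least $L/q$ columns begin with color $b$. The hypothesis of Lemma \ref{sweep} therefore holds at each stage with $k=(1-1/q)L+1$. Every intermediate configuration thus has law at most $e^{CL+\beta(k+1)}\mu$. By the Cauchy--Schwarz inequality,
\[
E[(f(\sigma)-f(\chi))^2;\sigma\in\Omega_b]\le L^2e^{CL+\beta(k+1)}\mc D(f).
\]
The left-hand side is at least $\mu[(f-f^b)^2;\Omega_b]$, and $\tau\ge\beta-1$.
\end{proof}

\subsection{Equilibration in a box}
A boundary condition on $Q_n(x)$ is \emph{Dobrushin} if, for two colors $a',b'$, it equals $a'$ on the bottom side, $b'$ on the top side, and on each lateral side $a'$ up to some level and $b'$ above that level. Sides outside $\Lambda$ are absent. If the top or the bottom side is absent, we require $a'=b'$.

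A configuration is \emph{$(x,N)$-good} if, for some $n\in[N,2N]$, the boundary condition it induces on $Q_n(x)$ differs from a Dobrushin one in at most $N/\beta$ sites.

\begin{lemma}\label{box}
Let $N\le L/8$. Let $\bb M$ be a measure on pairs $(\sigma,\sigma')$ whose marginals are both bounded by $\mu$. Suppose that, $\bb M$-almost everywhere, $\sigma$ is $(x,N)$-good and $\sigma=\sigma'$ outside $Q_N(x)$. Then
\[
\int[f(\sigma)-f(\sigma')]^2\,d\bb M\le C_\beta\,e^{CN}\,\mc D_{Q_{2N}(x)}(f).
\]
\end{lemma}

\begin{proof}
Decompose according to $n$, and compare both $f(\sigma)$ and $f(\sigma')$ with the mean of $f$ given the spins outside $B=Q_n(x)$. It is then enough to show that the Poincar\'e constant of $B$, with a boundary condition as above, is at most $C_\beta e^{CN}$.

Cut $B$ into an upper part $B^+$ and a lower part $B^-$ at the lower of the levels of its lateral sides. If the bottom side is absent take $B^+=B$, and if the top side is absent take $B^-=B$. Replace the configuration in $B^+$, from the top, by a sample of $\mu_{B^+}^{b'}$. Then replace it in $B^-$, from the bottom, by a sample of $\mu_{B^-}^{a'}$.

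Let $U$ be a stage of the first sweep, and disregard the exceptional boundary sites and the incomplete row. A boundary bond of $U$ whose outer color is not $b'$ lies in a row or a column whose other end has outer color $b'$. It therefore forces a broken bond in that line. Lemma \ref{sweep} applies with $k\le C(N/\beta+1)$, whatever the spins in $B\setminus U$. The same holds for the second sweep.

All intermediate laws thus have density at most $C_\beta e^{CN}$ with respect to the Gibbs measure of $B$. The final configuration is independent of the initial one, and we conclude as in Proposition \ref{global}.
\end{proof}

\begin{lemma}\label{good}
Suppose that $t(x_1-3N,x_1+3N)\le N/20$, and that $Q_{2N+1}(x)$ does not meet both $\Gamma$ and the top or bottom row. Given $[\Gamma]$, the configuration is $(x,N)$-good except with probability $C_\beta e^{-c\beta N}$.
\end{lemma}

\begin{proof}
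We may assume that $N\ge100\beta$. For all but $N/4$ values of $n\in[N,2N]$, the lateral sides of the outer boundary of $Q_n(x)$ lie on cut columns, and its top and bottom sides avoid $\Gamma$. For these $n$, the configuration $\sigma^\Gamma$ induces a Dobrushin condition. Choose $\lceil\beta\rceil$ of them, at mutual distance at least $N/(3\beta)$.

If the configuration is not good, each of the chosen boundaries has more than $N/\beta$ covered sites. A contour with $m$ edges covers at most $Cm$ sites of each boundary, and covers sites in at most $1+3\beta m/N$ of them. If the count on each boundary is truncated at $N/\beta$, this contour contributes at most $Cm$ to the sum of the counts. The contours involved therefore have total length at least $cN$. Apply (P1) to the $C\beta N$ boundary sites.
\end{proof}

\section{Moving the interface}
\label{s6}

\subsection{Vertical translations}
For a decorated interface placed in $\Lambda$, let $d_i=\min\{h(i),L-h(i)\}$. We say that it is \emph{clear} if $d_i\ge1000$ and $t(i-d_i,i+d_i)\le d_i/200$ for all $i$.

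\begin{lemma}\label{shift}
Let $\mc A$ be a set of shapes. For each of them fix at most $n+1\le L$ consecutive vertical translates, all clear, such that the sum of $\sum_ie^{-d_i}$ over these translates is at most $\epsilon\le1$. Let $\Gamma^+$ and $\Gamma^-$ be the highest and the lowest translate. Draw the shape from $\mb Q$. There is a coupling of $\sigma^+\sim\mu(\cdot|[\Gamma^+])$ and $\sigma^-\sim\mu(\cdot|[\Gamma^-])$ such that, whenever $|f|\le1$,
\[
E\big[|f(\sigma^+)-f(\sigma^-)|;\mc A\big]\le C_\beta\Big\{\Big(\frac{nL\,\mc D(f)}w\Big)^{1/2}+\epsilon\Big\}.
\]
\end{lemma}

\begin{proof}
We lower the interface by one unit by passing a kink from left to right. Let $p_1<\dots<p_m$ be the free positions, other than the two extreme ones. Define $\Gamma_k$ by lowering the part of $\Gamma$ to the left of $p_k$ and inserting a vertical edge at $p_k$. Set $\Gamma_0=\Gamma$ and $\Gamma_{m+1}=\Gamma-(0,1)$. The insertion adds one wall, and so multiplies the weight by $e^{-\beta-\kappa}$.

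Two consecutive interfaces differ only between $p_k$ and $p_{k+1}$. Couple their small contours as in Section \ref{s3}, and concatenate these couplings. We go from $\sigma^+$ to $\sigma^-$ in at most $nL$ steps.

To a step $(\sigma,\sigma')$ attach the site $x=(i,h(i))$, where $i=p_k+\frac12$, or $i=1$ if $k=0$. Let $N\le d_i/4$ be the smallest power of two such that the modified pieces lie in $Q_N(x)$, $\sigma=\sigma'$ outside $Q_N(x)$, and $\sigma$ is $(x,N)$-good. Set $N=\infty$ if there is none.

Suppose that $t(i-3M,i+3M)\le M/25$ for a power of two $M\le d_i/4$. By (P3) and Lemma \ref{good}, $N\le M$ except with conditional probability $C_\beta e^{-c\beta M}$. Since the interface is clear, this applies to the largest such power. The expected number of steps with $N=\infty$ is therefore at most $C_\beta\epsilon$. By \eqref{walls}, the expected number of steps with $N=M$ is at most $C_\beta nLe^{-c\beta M}$.

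Fix $x$ and $M$. Each of the two decorated interfaces of a step determines the original one up to $CM$ choices. By clearness, the right-hand side of \eqref{ideal} is bounded. Hence the intensity measure of the steps with these values of $x$ and $N$ has both marginals bounded by $C_\beta M\mu/w$. Apply Lemma \ref{box}, sum over $x$, and use the Cauchy--Schwarz inequality. The steps with $N<\infty$ contribute at most
\[
C_\beta\sum_M\big(nLe^{-c\beta M}\big)^{1/2}\big(e^{CM}\mc D(f)/w\big)^{1/2}.
\]
The series converges because $\beta$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Finiteness follows from Lemma \ref{loc}. Fix a smooth $\phi:\bb R\to[0,1]$, supported in $[1/4,3/4]$, with $\phi(1/2)=1$. For a test function $G$, let $f=\phi(L^{-2}[A+\mathsf S_G])$ on $\mc W$, and $f=0$ elsewhere. By Lemma \ref{loc} and \eqref{loclim},
\[
\mc D(f)\le CwL^{-2}\big(\|A+\mathsf S_G\|^2+o(1)\big).
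\]
Apply Lemma \ref{shift} to the shapes with vertical extent at most $L^{2/3}$ and $t(1,L)\le L/10^4$, moving $h(i_0)$ from $\lfloor L/2\rfloor$ to $\lfloor L/5\rfloor$. The function $f$ changes by $1-o(1)$, and $\epsilon\to0$. Thus $\|A+\mathsf S_G\|$ is bounded below by a positive constant which does not depend on $G$. Hence $\|\eta\|>0$, and $\mf m>0$ by coercivity.
\end{proof}

\subsection{The edges of the plateau}

\begin{proposition}\label{edge}
Suppose that $f=f_L$ satisfies $|f|\le1$ and $\mc D(f)=O(1/\theta_L)$. In the channel of type $(a,b)$,
\[
\mu\big[|f-f^b|;\mc W,\bar h\le4\ell\big]+\mu\big[|f-f^a|;\mc W,\bar h\ge L-4\ell\big]=o(\ell w).
\]
\end{proposition}

\begin{proof}
We treat the first term; the second is handled in the same way. We lower the interface until it almost touches the bottom side, and then open a hole at its lowest point.

\smallskip\noindent\emph{Step 1. Lowering the interface.} Let $i^*$ be the leftmost cut column of minimal height, and let
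\begin{equation}\label{Xi}
\Xi=\sum_{1\le i\le j\le L}\exp\Big\{\frac\beta8\,t(i,j)-\frac{j-i}8-[h(i)-h(i^*)]\Big\}.
\end{equation}
Let $\mc A$ be the set of shapes with a cut column, with vertical extent at most $L^{2/3}$, and with $\Xi\le K$. By Lemma \ref{min}, $\mb Q(\mc A)\ge1-C_\beta/K-o(1)$. On $\mc A$ we have $\sum_ie^{-[h(i)-h(i^*)]}\le K$. Since $h$ oscillates by at most $t(i,j)$ on $[i,j]$, we also have
\begin{equation}\label{cone}
t(i-m,i+m)\le\frac C\beta\big[\log K+m+h(i)-h(i^*)\big]\qquad\text{for all }i,m.
\end{equation}

Take $K$ large and $D=\lceil2\log K\rceil$. By \eqref{cone}, all translates with $h(i^*)\ge D$ and $\bar h\le4\ell$ are clear. Lemma \ref{shift} applies to them with $\epsilon=C/K$ and $n\le5\ell$. Moving from any such translate to the one with $h(i^*)=D$ thus changes $f$, in mean, by at most $C_\beta/K+o(1)$.

Let $\sigma$ be the configuration in the latter position, with the shape restricted to $\mc A$. By \eqref{ideal}, its law is at most $C\mu/w$. It suffices to show that $E|f(\sigma)-f^b|\to0$ for fixed $K$.

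\smallskip\noindent\emph{Step 2. Opening a hole.} Let $\chi\sim\mu^b$ be independent of $\sigma$. By \eqref{cone} there is $C_0$ such that, for $K'$ large, the interface over $[i^*-m-2,i^*+m+2]$ lies below the row $y_m=\lceil K'+C_0m/\beta\rceil$, for all $m$. Let
\[
U_m=\{x\in\Lambda:|x_1-i^*|\le m,\ x_2\le y_m\},\qquad0\le m\le L.
\]
By (P1), except with probability $Ce^{-K'}+o(1)$, the following holds for all $m$. In the rows $y_m,y_m+1,y_m+2$, and within $m+2$ columns of $i^*$, each of $\sigma$ and $\chi$ has at most $y_m$ sites of color other than $b$. We work on this event.

Exchange the spins of $\sigma$ and $\chi$ one site at a time, first in $U_0$, then in $U_1\setminus U_0$, and so on. Let $(\sigma',\chi')$ be the pair at a stage between $U_m$ and $U_{m+1}$. Only the bonds on the boundary of the exchanged set can change the total energy, and they do not if all four spins involved equal $b$. Hence
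\[
\mu(\sigma)\mu(\chi)\le e^{C\beta y_m}\mu(\sigma')\mu(\chi')\le C'e^{Cm}\mu(\sigma')\mu(\chi'),
\]
where $C'$ denotes constants depending on $\beta$ and $K'$.

In $\chi'$ a contour with at least $m-1$ edges crosses the bond above $(i^*,D)$. Such configurations have $\mu$-measure at most $(Ce^{-\beta})^{m-1}$. For given $i^*$ and a given stage, the exchange is injective. The law of $\sigma'$ on $\{i^*=i\}$ is therefore at most
\begin{equation}\label{hole}
C'w^{-1}e^{-(\beta-C)m}\mu .
\end{equation}
This also holds, with $m=0$, while $U_0$ is being exchanged.

Apply the Cauchy--Schwarz inequality at each stage, and sum over $m$ and $i$. The final configuration $\sigma''$ satisfies
\[
E|f(\sigma)-f(\sigma'')|\le C'\big(L\,\mc D(f)/w\big)^{1/2}\to0 .
\]
By \eqref{hole} and \eqref{w}, the law of $\sigma''$ is at most $e^{CL}\mu$. By (P1), with probability tending to one most sites on each side of the square have color $b$ in $\sigma''$, so that $\sigma''\in\Omega_b$. Proposition \ref{global} now gives $E|f(\sigma'')-f^b|\to0$. Finally, let $K'\to\infty$.
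\end{proof}

\section{Computation of the Dirichlet form}
\label{s7}

\begin{proposition}\label{main}
Suppose that $f=f_L$ satisfies $|f|\le1$ and $\mc D(f)=O(1/\theta_L)$, and that $|\mc Lf|\le e^{-L}$ on the channels. Then, for every $a\in S$,
\[
\theta_L\,\mc B(f,F^a)=\frac1q\sum_{b\ne a}r(a,b)\,(f^a-f^b)+o(1).
\]
\end{proposition}

Fix a channel $\mc W$ of type $(a,b)$, and let $\Delta=f^a-f^b$. Let $\psi$ be the piecewise linear function equal to $1$ on $[3\ell,L-3\ell]$ and to $0$ outside $[2\ell,L-2\ell]$. Define
\[
u=\psi(\bar h)\,\big[f-f^b-\Delta\,\Theta(\bar h)\big]\ \text{ on }\mc W,\qquad u=0\ \text{ elsewhere}.
\]
Let $\widehat E[\,\cdot\,|\Lambda']$ be the conditional expectation given the spins in $\Lambda'$, under $\mu(\cdot|\mc W)$. Let $\tilde u=\widehat E[u|\Lambda']$, with $\tilde u=0$ on the patterns which do not occur in $\mc W$. Then
\[
G_L=\tilde u\;\mb 1\{3\ell/2\le h(i_0)\le L-3\ell/2\}
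\]
is, up to a translation, a test function. Write $\|\cdot\|_\nu$ and $\|\cdot\|_w$ for the norms of $L^2(\nu)$ and $L^2(\mu/w)$, and let $\Lambda^\circ=[8\ell,L-8\ell]^2\cap\Lambda$.

\begin{lemma}\label{GL}
We have $\sum_{x\in\bb Z^2}\|\nabla_xG_L\|_\nu=O(1)$, and the sum over the sites within distance $R$ of $\bb Z^2\setminus\Lambda^\circ$ is $o(1)$. For $\zeta\in\bb RA+\mc X$,
\begin{equation}\label{transfer}
\bb B(\mathsf S_{G_L},\zeta)=w^{-1}\sum_{x\in\Lambda^\circ}\mu[\mf b_x(u,\zeta);\mc W]+o(1).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The function $u$.} We prove the two bounds with $\|\nabla_xu\|_w$ in place of $\|\nabla_xG_L\|_\nu$. By Lemma \ref{loc}(a), outside a negligible set $\nabla_xu$ is the sum of the two terms given by the product rule.

The term containing $\nabla_x(f-\Delta\Theta(\bar h))$ has squared norms adding up to $O(L^{-2})$. Its norms therefore add up to $O(\sqrt n/L)$ over any set of $n$ sites. This is $O(1)$ for $\Lambda$, and $o(1)$ for a set of $O(L\ell)$ sites.

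The other term is bounded by $(L\ell)^{-1}|\nabla_xA|\,|f-f^b|$ on $\{\bar h\le4\ell\}$, and similarly near the top. It vanishes for all but $O(L\ell)$ sites $x$, and for a typical configuration it vanishes for all but $O(L)$ sites. Proposition \ref{edge}, the fourth moment bound of Lemma \ref{loc} and the Cauchy--Schwarz inequality give
\[
\sum_x\mu\big[|\nabla_xA|^2(f-f^b)^2;\mc W,\bar h\le4\ell\big]=o(L\ell w).
\]
So the norms of this term add up to $o(1)$. We have also shown that
\begin{equation}\label{Du}
\mc D(u)=O\big(w/(L\ell)\big).
\end{equation}

\smallskip\noindent\emph{Step 2. The indicator.} Suppose that the spins in $\Lambda'$ display a connected set of $L/100$ dual edges reaching a height outside $[7\ell/4,L-7\ell/4]$. Then $u=0$ on every completion in $\mc W$, and so $\tilde u=0$. Hence, outside a negligible set, $\tilde u$ vanishes whenever a change of one spin alters the indicator in $G_L$. The contribution of distant sites $x$ decays exponentially with their distance to $\Lambda$, by the proof of Lemma \ref{loc}. By Lemma \ref{tv}, we may thus replace $\|\nabla_xG_L\|_\nu$ by $\|\mb 1_{\mc W}\nabla_x\tilde u\|_w$, with a negligible total error. Moreover, only configurations with $\bar h\in[5\ell/4,L-5\ell/4]$ matter.

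\smallskip\noindent\emph{Step 3. The conditional expectation.} Fix a change $\sigma\mapsto\sigma^x$ of the spin at $x\in\Lambda'$. Let $M_x$ be $e^{-\beta[H(\sigma^x)-H(\sigma)]}$ divided by its conditional expectation. By Lemma \ref{loc}(a), up to an error of negligible norm,
\begin{equation}\label{commute}
\tilde u(\sigma^x)-\tilde u(\sigma)=\widehat E\big[M_x\{u(\sigma^x)-u(\sigma)\}\big|\Lambda'\big]+\widehat{\mathrm{Cov}}(u,M_x|\Lambda').
\end{equation}
The first term has norm at most $C_\beta\|\nabla_xu\|_w$. If $x$ has no neighbor outside $\Lambda'$, then $M_x=1$ and the covariance vanishes.

Suppose that $x$ has such a neighbor. Let $\sigma,\sigma'$ be conditionally independent samples of $\mu(\cdot|\mc W)$ with the same spins in $\Lambda'$. Exchange their values on the connected components of $\{y:\sigma_y\ne\sigma'_y\}$ adjacent to $x$, provided that both results lie in $\mc W$, and do nothing otherwise. This is an involution which preserves the joint law. Let $\sigma''$ be the image of $\sigma$.

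We claim that, outside a negligible set, these components have diameter at most $CW$. The two interfaces share a path crossing $\Lambda'$. By \eqref{walls}, each of them has vertical extent at most $W$ over the first $3W$ columns, and over the last $3W$ columns. So, apart from two squares of side $CW$, every site of $\Lambda\setminus\Lambda'$ at which $\sigma\ne\sigma'$ is covered by a small contour of $\sigma$ or of $\sigma'$. The claim follows from (P3).

By Lemma \ref{loc}(a), the exchange is therefore performed outside a negligible set. It reverses the sign of $M_x(\sigma)-M_x(\sigma')$. Up to a negligible error, the covariance in \eqref{commute} thus equals
\[
\tfrac12\,\widehat E\big[\{u(\sigma)-u(\sigma'')\}\{M_x(\sigma)-M_x(\sigma')\}\,\big|\,\Lambda'\big].
\]
Apply Lemmas \ref{box} and \ref{good}, together with \eqref{walls}, at a scale $N=CW$. The squared norm of the covariance is at most $C_\beta e^{CW}\mc D_{Q_{2N}(x)}(u)/w$, plus a negligible term. By \eqref{Du}, the norms add up, over the at most $4L$ sites concerned, to
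\[
O\Big(\big(Le^{CW}\mc D(u)/w\big)^{1/2}\Big)+o(1)=O\big((L^{1/10}/\ell)^{1/2}\big)+o(1)=o(1).
\]
This proves the first two assertions.

\smallskip\noindent\emph{Step 4. Proof of \eqref{transfer}.} By translation invariance,
\[
\bb B(\mathsf S_{G_L},\zeta)=\sum_{x\in\bb Z^2}\int\mf b_x(G_L,\zeta)\,d\nu .
\]
The sites outside $\Lambda^\circ$ contribute $o(1)$ by the second assertion. Let $x\in\Lambda^\circ$. By Lemma \ref{loc}(c), we may regard $\zeta-\zeta\circ\pi_x$ as a function of the spins in $\Lambda'$. By Lemma \ref{tv}, the integral equals $w^{-1}\mu[\mf b_x(\tilde u,\zeta);\mc W]$ up to a negligible error. By \eqref{commute}, $\mc L_x\tilde u=\widehat E[\mc L_xu|\Lambda']$ up to a negligible error, so $\tilde u$ may be replaced by $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
It is enough to argue along subsequences, so assume that $\Delta\to\Delta_\infty$. By Lemma \ref{GL}, the sequence $\eta_L=\Delta A+\mathsf S_{G_L}$ is bounded in $\mc H$.

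Let $\psi_1$ be the piecewise linear function equal to $1$ on $[6\ell,L-6\ell]$ and to $0$ outside $[5\ell,L-5\ell]$. Consider the pairs
\[
(g,\zeta)=\big(L^{-2}\psi_1(\bar h)\,\mathsf S_G\,\mb 1_{\mc W},\ \mathsf S_G\big)\qquad\text{and}\qquad(g,\zeta)=(F^a,A),
\]
where $G$ is a fixed test function. We claim that in both cases
\begin{equation}\label{two}
\frac{L^2}w\sum_{x\in\Lambda}\mu[\mf b_x(f,g);\mc W]=\bb B(\eta_L,\zeta)+o(1).
\end{equation}

By Lemma \ref{loc}, $\|\nabla_xg\|_w\le C_\beta L^{-2}$ for all $x$. By \eqref{sector}, the $O(L\ell)$ sites outside $\Lambda^\circ$ therefore contribute $o(1)$. Let $x\in\Lambda^\circ$. Outside a negligible set, $\mf b_x(f,g)$ vanishes on $\mc W$ unless $\Gamma$ passes near $x$, and then $7\ell\le\bar h\le L-7\ell$. In this region the increments of $L^2g$ are those of $\zeta$, and the increments of $f-u$ are those of $\Delta A/L^2$, in each case up to a constant factor $1+o(1)$. So \eqref{two} follows from \eqref{loclim} and \eqref{transfer}.

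For the first pair, the sum in \eqref{two} equals $\mc B(f,g)$ up to a negligible multiple of $w$. Since $g$ is supported in $\mc W$, we have $|\mc B(f,g)|\le C_\beta e^{-L}w$. Hence $\bb B(\eta_L,\mathsf S_G)\to0$ for every $G$. Every weak limit point of $\eta_L$ lies in $\Delta_\infty A+\overline{\mc X}$, and by the uniqueness of $\eta$ it equals $\Delta_\infty\eta$.

For the second pair, the right-hand side of \eqref{two} thus converges to $\Delta_\infty\mf m$. By \eqref{w}, the channel contributes $(\omega/q)\,\mf m\,(f^a-f^b)+o(1)$ to $\theta_L\mc B(f,F^a)$, and the opposite amount to $\theta_L\mc B(f,F^b)$. By Lemma \ref{F}, the configurations outside the channels contribute $o(1)$. Sum over the channels.
\end{proof}

\section{Proof of Theorem \ref{t2}}
\label{s8}

Let $V$ be the equilibrium potential between $\mc E(I)$ and $\mc E(I')$, and let $F=\sum_{a\in I}F^a$. The functions $V$ and $F$ agree on $\mc E(I\cup I')$, and $\mc LV=0$ elsewhere. Hence
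\[
\mathrm{cap}(\mc E(I),\mc E(I'))=\mc B(V,V)=\mc B(V,F).
\]
By the sector condition and Lemma \ref{F}, $\mc D(V)=O(1/\theta_L)$. So Proposition \ref{main} applies to $V$.

We have $V^a\to1$ for $a\in I$, and $V^a\to0$ for $a\in I'$. For the other colors, $\mc B(V,F^a)=0$. Every limit point of $(V^a)_{a\in S}$ is therefore harmonic for $Y$ outside $I\cup I'$. By Theorem \ref{t1}, $Y$ is irreducible, so this limit is its equilibrium potential. Summing Proposition \ref{main} over $a\in I$ completes the proof. \qed

\section{Metastability}
\label{s9}

We prove Theorem \ref{t3}. Let $\iota:\ell^2(S)\to L^2(\mu)$ be the isometry which maps the normalized indicator of $a$ to that of $\Omega_a$. Let $\Pi=\iota\iota^*$ and $\mc R=(1-\theta_L\mc L)^{-1}$. We claim that, in operator norm,
\begin{equation}\label{res}
\|\mc R-\iota(1-\mc L_Y)^{-1}\iota^*\|\to0 .
\end{equation}
If $f=\mc Rg$, then $\theta_L\mc B(f,f)\le\mu[g^2]$. Proposition \ref{global} gives $\|(1-\Pi)\mc R\|\to0$, and the same argument for the adjoint gives $\|\mc R(1-\Pi)\|\to0$.

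It remains to consider $g=\mb 1_{\Omega_b}$. Then $0\le f\le1$ and $|\mc Lf|\le1/\theta_L$. Multiply the equation $f-\theta_L\mc Lf=g$ by $F^a$ and integrate. Proposition \ref{main} yields
\[
f^a+\sum_{e\ne a}r(a,e)(f^a-f^e)=\mb 1\{a=b\}+o(1),
\]
which proves \eqref{res}.

By \eqref{sector}, the numerical range of $-\mc L$ lies in a sector of half-angle less than $\pi/2$ which does not depend on $L$. Together with \eqref{res}, this gives (b). It also shows that the spectral projection $\Pi_0$ of the $q$ small eigenvalues satisfies $\|\Pi_0-\Pi\|\to0$.

By the resolvent identity, \eqref{res} extends to the resolvents at all points outside the opposite sector. Cauchy's formula for the semigroup then gives
\begin{equation}\label{semi}
\|e^{t\theta_L\mc L}-\iota e^{t\mc L_Y}\iota^*\|\to0,\qquad t>0 .
\end{equation}
Since $\mu(\Omega_a\triangle\mc E^a)\to0$, assertion (a) follows from the Markov property.

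For (c), let $P_t$ be the adjoint semigroup, which acts on densities. The sector condition gives $\mc D(P_tg)\le C_\beta\,\mu[g^2]/t$. With $t_0=\theta_L/L^4$, Proposition \ref{global} yields $\|(1-\Pi)P_{t_0}\|\to0$. Therefore $\|(1-\Pi_0^*)P_{t_0}\|\le1/2$ for large $L$, and so $\|(1-\Pi_0^*)P_{\theta_L/L}\|\le2^{-L^3}$.

Every initial density has norm at most $e^{C_\beta L^2}$. The density $\varrho$ at time $\theta_L/L$ thus satisfies $\|\varrho-\Pi\varrho\|=o(1+\|\varrho\|)$. Since $\Pi\varrho$ is a bounded function, $\varrho$ is within $o(1)$ of a mixture of the normalized indicators of the cells, uniformly in the starting point.

By \eqref{semi}, the worst distance to equilibrium at time $t\theta_L$ is then at most that of $Y(t)$, plus $o(1)$. The reverse inequality follows by starting from the measures $\mu^a$. The distance for $Y$ is continuous and strictly decreasing in $t$, and (c) follows. \qed

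\section{Proof of Theorem \ref{t4}}
\label{s10}

Fix $s>0$, and let $f(\sigma)=\bb E_\sigma[e^{-sT/\theta_L}]$. On the valleys $\mc E^b$, $b\ne a$, we have $f=1$ and $F^a=0$. Elsewhere, $\theta_L\mc Lf=sf$. Hence
\[
\mc B(f,f)=\mc B(f,f-1)\le s/\theta_L,\qquad\theta_L\,\mc B(f,F^a)=-s\,\mu[fF^a].
\]
Let $\lambda=\sum_{b\ne a}r(a,b)$. Proposition \ref{main} gives $\lambda(f^a-1)=-sf^a+o(1)$. Thus $\mu^a[f]\to\lambda/(\lambda+s)$, and $T/\theta_L$ converges to an exponential variable of rate $\lambda$.

It remains to prove uniform integrability. Theorem \ref{t3}(b) for the heat-bath dynamics gives $\mathrm{Var}_\mu(g)\le C_\beta\theta_L\mc D(g)$ for all $g$. If $g$ vanishes on a valley, it follows that $\mu[g^2]\le C_\beta\theta_L\mc B(g,g)$. The semigroup killed at time $T$ therefore has norm at most $e^{-t/(C_\beta\theta_L)}$. Hence $\bb P_{\mu^a}[T>t\theta_L]\le Ce^{-t/C_\beta}$, and the mean converges. \qed

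\section{Appendix}

We estimate the shape of the interface near its lowest point.

\begin{lemma}\label{min}
Let $\Xi$ be given by \eqref{Xi}, with $\Xi=0$ if there is no cut column. Then $\mb Q[\Xi]\le C_\beta$.
\end{lemma}

\begin{proof}
We use the description of $\mb Q$ by independent pieces. Up to a bounded factor, the heights of the successive cut columns on either side of a given one form independent symmetric random walks with exponential tails. We need two standard estimates for such a walk started at $0$; see \cite[Section 5.1]{LL}.

First, it stays above $-y$ during $n$ steps with probability at most $C_\beta(1+y)(1+n)^{-1/2}$. As the widths of all pieces have exponential tails, the same bound holds with $n$ columns in place of $n$ steps. Second, let $p(n,k)$ be the probability that it visits the height $k\ge0$ at horizontal distance $n$ before becoming negative. Then $\sum_np(n,k)\le C_\beta(1+k)$.

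Fix $j-i$, and fix the walls counted in $t=t(i,j)$, relative to the position $i$. Let $i_1$ and $i_2$ be the nearest cut columns, or sides of the strip, which enclose $[i,j]$ and these walls. Then $m=i_2-i_1\le j-i+C(1+t)$. We sum the expectation of $e^{-[h(i)-h(i^*)]}$ over the location of this block.

Suppose that $i^*\le i_1$, and write $n=i_1-i^*$ and $k=h(i_1)-h(i^*)$. Then $h(i)-h(i^*)\ge k-t$. The walk to the left of $i^*$ stays non-negative, and the walk to the right of $i_2$ does not go below $-k-t$. The contribution of this case is at most
\[
C_\beta\sum_{n,k}p(n,k)\,e^{t-k}(1+k+t)\sum_{i^*}\frac1{\sqrt{i^*\,(L+1-m-n-i^*)}}\le C_\beta(1+t)e^t,
\]
because the last sum is bounded. The case $i^*\ge i_2$ is symmetric.

If $i_1<i^*<i_2$, then $h(i)-h(i^*)\ge-t$, and neither of the two outer walks goes below $-t$. This case contributes at most $C_\beta(1+t)^2e^t$.

Finally, we multiply by $e^{\beta t/8-(j-i)/8}$, average over the walls of the block, and sum over $j-i$. The sum converges by \eqref{walls}.
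\end{proof}

\begin{thebibliography}{99}

\bibitem{vdB} J. van den Berg: A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. Comm. Math. Phys. {\bf 152} (1993).

\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein: Metastability in stochastic dynamics of disordered mean-field models. Probab. Theory Related Fields {\bf 119} (2001).

\bibitem{BH} A. Bovier, F. den Hollander: {\it Metastability: a potential-theoretic approach}. Springer, 2015.

\bibitem{CGMS} F. Cesi, G. Guadagni, F. Martinelli, R. H. Schonmann: On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. J. Stat. Phys. {\bf 85} (1996).

\bibitem{DKS} R. Dobrushin, R. Koteck\'y, S. Shlosman: {\it Wulff construction: a global shape from local interaction}. Amer. Math. Soc., 1992.

\bibitem{Gal} G. Gallavotti: The phase separation line in the two-dimensional Ising model. Comm. Math. Phys. {\bf 27} (1972).

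\bibitem{GG} S. Ganguly, R. Gheissari: Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180 (2026).

\bibitem{GL} R. Gheissari, E. Lubetzky: Mixing times of critical two-dimensional Potts models. Comm. Pure Appl. Math. {\bf 71} (2018).

\bibitem{KS1} S. Kim, I. Seo: Approximation method to metastability: an application to nonreversible, two-dimensional Ising and Potts models without external fields. Ann. Probab. {\bf 53} (2025).

\bibitem{KS2} S. Kim, I. Seo: Metastability of Ising and Potts models without external fields in large volumes at low temperatures. Comm. Math. Phys. {\bf 396} (2022).

\bibitem{KP} R. Koteck\'y, D. Preiss: Cluster expansion for abstract polymer models. Comm. Math. Phys. {\bf 103} (1986).

\bibitem{LMaS} C. Landim, D. Marcondes, I. Seo: A resolvent approach to metastability. J. Eur. Math. Soc. {\bf 27} (2025).

\bibitem{LMS} C. Landim, M. Mariani, I. Seo: Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes. Arch. Ration. Mech. Anal. {\bf 231} (2019).

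\bibitem{LS} C. Landim, I. Seo: Metastability of non-reversible random walks in a potential field, the Eyring-Kramers transition rate formula. arXiv:1605.01009; Comm. Pure Appl. Math. {\bf 71} (2018).

\bibitem{LL} G. F. Lawler, V. Limic: {\it Random walk: a modern introduction}. Cambridge Univ. Press, 2010.

\bibitem{LeS} J. Lee, I. Seo: Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring-Kramers formula. Probab. Theory Related Fields {\bf 182} (2022).

\bibitem{Mar} F. Martinelli: On the two-dimensional dynamical Ising model in the phase coexistence region. J. Stat. Phys. {\bf 76} (1994).

\bibitem{NZ} F. R. Nardi, A. Zocca: Tunneling behavior of Ising and Potts models in the low-temperature regime. Stochastic Process. Appl. {\bf 129} (2019).

\bibitem{Nec} B. Nectoux: The Eyring-Kramers formula for non-Gibbsian diffusions in a double-well potential. arXiv:2612.22087 (2026).

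\bibitem{Spo} H. Spohn: Interface motion in models with stochastic dynamics. J. Stat. Phys. {\bf 71} (1993).

\bibitem{Var} S. R. S. Varadhan: Nonlinear diffusion limit for a system with nearest neighbor interactions II. In {\it Asymptotic problems in probability theory: stochastic models and diffusions on fractals}, Longman, 1993.

\end{thebibliography}

\end{document}
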